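# Optimality of the Leray–Hopf estimates, with an application to Shinbrot's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray–Hopf solutions of the three-dimensional Navier–Stokes equations satisfy $u\in L^{10/3}_{t,x}$, $P\in L^{5/3}_{t,x}$, $u\cdot\nabla u\in L^{5/4}_{t,x}$, $\partial_t u\in L^{4/3}_tH^{-1}_x$ and $u\in H^{2/5}_tL^2_x$. We prove that none of these exponents can be improved: for a Baire-generic datum in $L^2_\sigma(\mathbb R^3)$, every Leray–Hopf solution fails every better bound. This settles, for Leray–Hopf solutions, the range left open by the nonlinear open mapping principle, and it disproves a 1971 conjecture of Shinbrot on fractional time derivatives.

The same failure occurs locally for unforced flows in a ball with no-slip boundary conditions, and for generic data and forces in any domain. The proofs rest on a travelling vortex which keeps its energy for the whole viscous time, at arbitrarily large Reynolds number.

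## 1 Introduction

The theory of weak solutions of the three-dimensional Navier–Stokes equations
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u^0 \tag{1.1}$$
is built on one estimate. Let $\Omega$ be an open subset of $\mathbb R^3$, or the torus $\mathbb T^3$. Let $L^2_\sigma$ and $H^1_\sigma$ be the closures in $L^2$ and $H^1$ of the space $C^\infty_{c,\sigma}(\Omega)$ of solenoidal test fields. For $u^0\in L^2_\sigma$ and $f\in L^2(0,\infty;L^2_\sigma)$, Leray [Le] and Hopf [Ho] constructed a weak solution $u\in C_w([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}([0,\infty);H^1_\sigma)$ with
$$\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\le\|u^0\|_2^2+2\int_0^t\langle f,u\rangle\qquad\text{for all }t\ge0. \tag{1.2}$$
Any such solution is called a *Leray–Hopf solution*.

Take $\Omega=\mathbb R^3$ and $f=0$. On bounded time intervals, (1.2) and interpolation give
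$$\begin{aligned}
u&\in L^p_tL^q_x&&\text{if }\tfrac2p+\tfrac3q\ge\tfrac32,\quad 2\le q\le6,\\
P&\in L^p_tL^q_x&&\text{if }\tfrac2p+\tfrac3q\ge3,\quad 1<q\le3,\\
u\cdot\nabla u&\in L^p_tL^q_x&&\text{if }\tfrac2p+\tfrac3q\ge4,\quad 1\le q\le\tfrac32,\\
\partial_tu&\in L^{4/3}_t(H^1_\sigma)^*,&&u\in H^{2/5}_tL^2_x.
\end{aligned}\tag{1.3}$$
For the last bound, note that $u\otimes u\in L^2_tL^{3/2}_x\subset L^2_tH^{-1/2}_x$, so that $u\in L^2_tH^1_x\cap H^1_tH^{-3/2}_x$.

Linear theory does not decide whether (1.3) is optimal. The energy is supercritical, so a concentrated piece of the datum has a large Reynolds number. The nonlinearity might destroy such a piece long before viscosity alone would.

Guerra, Koch and Lindberg [GKL] proved a nonlinear open mapping principle, which converts solvability of a scale-invariant equation for a non-meagre set of data into an a priori estimate. They gave (1.1) as a model case, and Lindberg [Li] developed this application. For $p,q\in[2,\infty]$, he showed that a generic datum has no solution in $L^p(0,\infty;L^q)$ if $\frac2p+\frac3q<\frac32-\frac1{2p}$. In the remaining strip
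$$\frac32-\frac1{2p}\le\frac2p+\frac3q<\frac32 \tag{1.4}$$
he showed that solvability for all data is equivalent to the estimate
$$\|u^\nu\|_{L^p_tL^q_x}\le C\nu^{3-5/p-6/q}\|u^0\|_2^{4/p+6/q-2} \tag{1.5}$$
for the equations with viscosity $\nu$. This leaves the following problem.

**Question 1.1.** Is there $(p,q)$ in the strip (1.4) such that every $u^0\in L^2_\sigma(\mathbb R^3)$ has a Leray–Hopf solution in $L^p_tL^q_x$?

The corresponding problem for regularity in time is much older. J.-L. Lions obtained time derivatives in $L^2$ of every order less than $1/4$, see [JLL]. The Stokes equations give order $1/2$, and Shinbrot [Sh] proposed that the nonlinear equations do essentially as well.

**Conjecture 1.2.** Leray–Hopf solutions belong to $H^\gamma(0,T;L^2)$ for every $\gamma<1/2$.

Zhang [Zh] proved this in two dimensions, and conditionally in three. To our knowledge, both problems have remained open. We answer both in the negative.

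**Theorem (Rough version).** *For a generic datum of finite energy, no Leray–Hopf solution improves on any of the scaling relations in (1.3).*

We state the result on $\mathbb R^3$ in Section 1.1 and its local versions in Section 1.2. Section 1.3 describes the mechanism and the earlier work on which we draw.

### 1.1 The Cauchy problem in the whole space

Since our forces are solenoidal, any pressure satisfies $-\Delta P=\operatorname{div}\operatorname{div}(u\otimes u)$. This is the only property of $P$ that we use.

**Definition 1.3.** Let $G\subset\Omega$ be open. A Leray–Hopf solution $u$ is *saturated in $G$* if the following hold for all $T>0$, $p,q\in[1,\infty]$ and $\gamma\in(0,1)$:

1. if $u\in L^p(0,T;L^q(G))$, then $\frac2p+\frac3q\ge\frac32$;
2. if some pressure lies in $L^p(0,T;L^q(G))$, then $\frac2p+\frac3q\ge3$;
3. if $u\cdot\nabla u\in L^p(0,T;L^q(G))$, then $\frac2p+\frac3q\ge4$;
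4. if $\partial_tu\in L^p(0,T;H^1_\sigma(G)^*)$, then $p\le\frac43$;
5. if $u\in H^\gamma(0,T;L^2(G))$, then $\gamma\le\frac25$.

**Theorem A.** *Let $\Omega=\mathbb R^3$ and $f=0$. For a residual set of data $u^0\in L^2_\sigma$, every Leray–Hopf solution is saturated in $\mathbb R^3$.*

For such data and $2\le q\le6$, we therefore have
$$u\in L^p(0,T;L^q)\iff\tfrac2p+\tfrac3q\ge\tfrac32,\qquad\qquad u\in H^\gamma(0,T;L^2)\iff\gamma\le\tfrac25.$$
In particular, the answer to Question 1.1 is negative. The Onsager-critical class $L^3_tB^{1/3}_{3,\infty}$ of [CCFS], which lies on the lower edge of (1.4) in terms of scaling, is excluded too, because it embeds into $L^3_tL^4_x$. Not even a logarithm of integrability can be gained, see Remark 4.3.

### 1.2 Bounded domains and local failure

The proof of Theorem A uses translations to infinity, as does the principle of [GKL]. Bounded domains and the torus are singled out there as an obstacle. Our next two results use concentration at a point instead.

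**Theorem B.** *Let $\Omega$ be any non-empty open subset of $\mathbb R^3$, or $\mathbb T^3$. For a residual set of pairs $(u^0,f)\in L^2_\sigma\times L^2(0,\infty;L^2_\sigma)$, every Leray–Hopf solution is saturated in every non-empty open set $G\subset\Omega$.*

In a symmetric setting no force is needed. In cylindrical coordinates $(r,\theta,z)$, call a field *swirl-free* if it has the form $v^r(r,z)e_r+v^z(r,z)e_z$. Let $\mathcal X$ be the $L^2$ closure of the swirl-free fields in $C^\infty_{c,\sigma}(B_1)$.

**Theorem C.** *Let $\Omega=B_1$ or $\Omega=\mathbb R^3$, and let $f=0$. For a residual set of data $u^0\in\mathcal X$, every Leray–Hopf solution is saturated in every neighbourhood of the origin. If $\Omega=\mathbb R^3$, the set can be chosen so that the solution is also unique, is smooth for $t>0$, and satisfies the energy equality.*

**Corollary D.** *Conjecture 1.2 is false without forcing in $\mathbb R^3$ and in the ball. With a force in $L^2_tL^2_x$, it is false in every domain.*

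### 1.3 Long-lived vortices

A vortex of size $\ell$ and $L^2$ norm $\varepsilon$ has speed $U=\varepsilon\ell^{-3/2}$. Its turnover time $\ell/U$ is much shorter than its viscous time $\ell^2$. Lindberg's threshold, and Shinbrot's exponent $1/2$, are what one obtains if every vortex disappears after one turnover. The bounds (1.3) are attained if some vortex survives for a time comparable to $\ell^2$ and keeps moving at speed comparable to $U$.

We show that a swirl-free vortex with one-signed vorticity does both.

* **It survives.** Its impulse is conserved and $|\omega|/r$ obeys a maximum principle. Together these bound the enstrophy uniformly in time and viscosity. With viscosity $\nu$ and a fixed datum, this gives $\|u^\nu\|_{L^p_tL^q_x}\gtrsim\nu^{-1/p}$, which violates (1.5) throughout (1.4).
* **It moves.** There are no steady swirl-free Euler flows of finite energy in the relevant class.

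Both properties persist under a swirl-free external flow. This is what allows us to treat the ball, where perturbation theory would lose a factor exponential in the Reynolds number.

Several ingredients are known. The maximum principle and the conservation of impulse are classical, see [UY, GS]. The velocity bound in Lemma 2.1 is due to Feng and Šverák [FS]. The non-existence of steady states goes back to Jiu and Xin [JX], and the identity that we use to prove it appears in Choi and Jeong [CJ]. The combination of Baire's theorem with translations comes from [GKL, Li]. The generic uniqueness argument in Theorem C is that of P.-L. Lions [PLL], see also Galeati [Ga].

## 2 Tools from the theory of axisymmetric flows

We write $x^\perp=(-x_2,x_1,0)=re_\theta$. Norms without a domain are taken over $\mathbb R^3$. In this section, $\xi$ is an axisymmetric $C^1$ function which decays, together with its gradient, faster than any exponential. We set
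$$\omega=\xi x^\perp,\qquad v=\mathcal B\xi\equiv\operatorname{curl}(-\Delta)^{-1}\omega,\qquad N(\xi)\equiv\|\xi\|_\infty+\|\xi\|_1+\|r^2\xi\|_1.$$
The field $v$ is solenoidal and swirl-free, and $\operatorname{curl}v=\omega$, that is, $\partial_zv^r-\partial_rv^z=r\xi$.

### 2.1 Velocity bounds

**Lemma 2.1.** *We have $\|\omega\|_1+\|v\|_{7/4}+\|v\|_{H^1}+\|v\|_\infty\le CN(\xi)$.*

**Proof.** Assume $N(\xi)=1$. Then
$$\|\omega\|_1^2\le\|\xi\|_1\|r^2\xi\|_1\le1,\qquad \|\nabla v\|_2^2=\|\omega\|_2^2\le\|\xi\|_\infty\|r^2\xi\|_1\le1.$$
Since $|v|\le C|x|^{-2}*|\omega|$, the Hardy–Littlewood–Sobolev inequality bounds $\|v\|_q$ for $3/2<q\le6$.

It remains to bound $\int_{B_1(x)}|x-y|^{-2}|\omega(y)|\,dy$. Let $d$ be the distance from $x$ to the axis. If $d\le2$, then $|\omega|\le3$ on $B_1(x)$ and we are done.

If $d>2$, then $|\omega|\le2d$ on $B_1(x)$, so $B_{1/d}(x)$ contributes at most $C$. For $s\le1$, the ball $B_s(x)$ has at least $cd/s$ disjoint images under rotations about the axis, whence $\int_{B_s(x)}|\omega|\le Cs/d$. The dyadic shells with radii $s\in[1/d,1]$ thus contribute at most $C\sum_s(sd)^{-1}\le C$. ∎

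### 2.2 Swirl-free fields are uniformly unsteady

A *test pair* in a ball $B$ is a pair $\varphi\in C^\infty_{c,\sigma}(B)$, $\psi\in C_c^\infty(B)$ with $\|\varphi\|_{C^2},\|\psi\|_{C^2}\le1$.

**Lemma 2.2.** *For every $\Lambda>0$ there are $c_0,L>0$ with the following property. If $N(\xi)\le\Lambda$ and $v=\mathcal B\xi$ satisfies $\|v\|_2^2\ge\frac12$, then there is a test pair, in some ball of radius $L$, such that*
$$\int v\otimes v:\nabla\varphi\ge c_0,\qquad\int v\otimes v:\nabla^2\psi\ge c_0.$$

**Proof.** Suppose that the conclusion fails for $v_k=\mathcal B\xi_k$ with $c_0=1/k$ and $L=k$. Constants in this proof may depend on $\Lambda$.

*Step 1: a non-zero limit.* The bound in $L^{7/4}$ and interpolation give $\|v_k\|_3\ge c$. Summing over unit cubes $Q$,
$$\|v_k\|_3^3\le C\|v_k\|_{H^1}^2\sup_Q\|v_k\|_{L^3(Q)},$$
so $\|v_k\|_{L^3(Q_k)}\ge c$ for some $Q_k$. By rotation invariance and the bound on $\|v_k\|_3$, these cubes lie within a bounded distance of the axis.

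After translating along the axis and passing to a subsequence, $v_k\to V\ne0$ in $L^3_{\rm loc}$ and $\xi_k\to\Xi$ weakly$^*$ in $L^\infty$. Here $V\in H^1\cap L^\infty$ is solenoidal and swirl-free, $\Xi\in L^1\cap L^\infty$, and $\operatorname{curl}V=\Xi x^\perp$.

It suffices to show that neither $\psi\mapsto\int V\otimes V:\nabla^2\psi$ on $C_c^\infty$ nor $\varphi\mapsto\int V\otimes V:\nabla\varphi$ on $C^\infty_{c,\sigma}$ vanishes identically. Indeed, a fixed test pair then works for all large $k$, a contradiction.

*Step 2: the first functional.* If it vanishes, the Fourier transform $F$ of $V\otimes V\in L^1$ satisfies $F(se):e\otimes e=0$ for all $s>0$ and all unit vectors $e$. Letting $s\to0$ gives $\int(V\cdot e)^2=0$, so $V=0$.

*Step 3: the second functional.* If it vanishes, then $\int(\operatorname{curl}V\times V)\cdot\varphi=0$ for all $\varphi\in C^\infty_{c,\sigma}$. Take $\varphi=\operatorname{curl}(\Psi e_\theta/r)=\nabla\Psi\times e_\theta/r$, where $\Psi\in C_c^\infty(\{r>0\})$ is axisymmetric. This gives
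$$\int\Xi\,V\cdot\nabla\Psi=0.$$
Since $\Xi V$ is bounded, cutting off in $\{r<\delta\}$ costs $O(\delta)$. The identity therefore holds for all axisymmetric $\Psi\in C_c^\infty(\mathbb R^3)$.

Let $\chi_R=\chi_1(\cdot/R)$, where $\chi_1\ge0$ is a radial cut-off equal to $1$ on $B_1$. Choosing $\Psi=z\chi_R$ and using $\Xi V\in L^1$, we find
$$\lim_{R\to\infty}\int\chi_RV^z\,\Xi\,dx=0. \tag{2.1}$$

On the other hand, incompressibility gives, for $v=v_k$ and $\xi=\xi_k$,
$$r\xi v^z=\partial_z(v^rv^z)+\tfrac12\partial_r\big((v^r)^2-(v^z)^2\big)+(v^r)^2/r.$$
Multiply by $\chi_R$ and integrate in $dr\,dz$. As $v^r=0$ on the axis, the boundary term is non-negative. Hence
$$\int\chi_Rv^z\xi\,dx\ge\int\chi_R\frac{(v^r)^2}{r^2}\,dx-\frac CR\int\frac{|v|^2}r\,dx.$$
Since $\operatorname{div}e_r=1/r$, the last integral is at most $2\|v\|_2\|\nabla v\|_2\le C$. Let $k\to\infty$, using Fatou's lemma, and then let $R\to\infty$. By (2.1), $V^r=0$. Thus $\partial_zV^z=0$, and $V=0$ because $V\in L^2$. ∎

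### 2.3 Strong solutions

A *strong solution* of (1.1) on $[0,T]$ is a bounded solution in $C([0,T];H^2\cap H^1_\sigma)\cap C^1([0,T];L^2_\sigma)$. We use the following classical facts.

**Theorem 2.3.** *Let $f=0$.*

1. *([So, RRS]) Let $\Omega=B_1$ or $\mathbb R^3$, and let $u^0\in C^\infty_{c,\sigma}(\Omega)$. There is a unique strong solution on a maximal interval $[0,T^*)$. It is smooth in $\Omega\times(0,T^*)$, and $\|\nabla u\|_2$ is unbounded if $T^*<\infty$. By uniqueness, it is swirl-free if $u^0$ is.*
2. *([La, UY, LMNP]) If $\Omega=\mathbb R^3$ and $u^0\in H^2\cap L^2_\sigma$ is swirl-free, there is a global swirl-free strong solution. It is smooth for $t>0$, and it preserves any higher Sobolev regularity of the datum.*

**Lemma 2.4** (Serrin [Se]). *Let $V$ be a strong solution on $[0,T]$ with force $F$. Every Leray–Hopf solution with data $(u^0,f)$ satisfies*
$$\sup_{t\le T}\|u-V\|_2\le\Big(\|u^0-V(0)\|_2+\int_0^T\|f-F\|_2\Big)\exp\Big(\frac14\int_0^T\|V\|_\infty^2\Big).$$

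**Proof.** Put $d=u-V$. Test the equation for $u$ with $V$, test the equation for $V$ with $d$, and use (1.2). This gives
$$\tfrac12\|d(t)\|_2^2+\int_0^t\|\nabla d\|_2^2\le\tfrac12\|d(0)\|_2^2+\int_0^t\big(\langle d\cdot\nabla d,V\rangle+\langle f-F,d\rangle\big).$$
The inequalities of Young and Grönwall finish the proof. ∎

## 3 A long-lived travelling vortex

Given $\varepsilon\in(0,\frac12]$ and $\ell>0$, we write
$$U=\varepsilon\ell^{-3/2},\qquad\nu=\frac1{U\ell}=\frac{\ell^{1/2}}\varepsilon,\qquad\tilde u(x,s)=U^{-1}u(\ell x,\ell s/U).$$
The time $t=\ell^2$ corresponds to $s=1/\nu$, and $\|\tilde u\|_2=\|u\|_2/\varepsilon$.

The constants $c,C$ are absolute. We say that $\ell$ is *small* if it lies below a threshold which may depend on $\varepsilon$, and later on a radius $\rho$ and a field $a$. The absolute constants $\tau,h,\kappa,L$ in the next definition, and $\eta$ in Proposition 3.2, are fixed in the proof of that proposition.

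**Definition 3.1.** A field $u$ *carries an $(\varepsilon,\ell)$-vortex in $G$* if, for every $s\in[0,\tau/\nu]$, there are a ball $B$ of radius $L$ with $\ell B\subset G$ and a test pair in $B$ such that
$$\int\tilde u(s)\otimes\tilde u(s):\nabla\varphi\ge\kappa,\qquad\int\tilde u(s)\otimes\tilde u(s):\nabla^2\psi\ge\kappa,\qquad\int\big(\tilde u(s+h)-\tilde u(s)\big)\cdot\varphi\ge\kappa. \tag{3.1}$$

### 3.1 The vortex in an external flow

Fix a radial function $0\le\xi^0\in C_c^\infty(B_1)$ with $\|\mathcal B\xi^0\|_2=1$. Let $T\le\ell^2$. A *drift* is a bounded, Hölder continuous, solenoidal, swirl-free field $u$ on $\mathbb R^3\times[0,T]$. Given a drift, solve the linear problem
$$\partial_t\xi+u\cdot\nabla\xi=\Delta\xi+\frac2r\partial_r\xi,\qquad\xi(x,0)=U\ell^{-2}\xi^0(x/\ell). \tag{3.2}$$

The operator on the right is the Laplacian $\Delta_5$ on $\mathbb R^4\times\mathbb R$, acting on functions of $(r,z)$. The drift lifts to a bounded Hölder field on $\mathbb R^5$, since $u^r$ vanishes on the axis. By classical theory [Fr], (3.2) has a unique bounded solution, and the maximum principle holds. The functions $\xi,\nabla\xi,\nabla^2\xi,\partial_t\xi$ are continuous and decay faster than any exponential.

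Put
$$\omega=\xi x^\perp,\qquad A=(-\Delta)^{-1}\omega,\qquad w=\operatorname{curl}A=\mathcal B\xi,\qquad Y=u-w.$$
Equation (3.2) says that $(\partial_t-\Delta)\omega=-\operatorname{curl}(\omega\times u)$. Therefore
$$\partial_tw-\Delta w+\omega\times u+\nabla\pi=0,\qquad\pi=(-\Delta)^{-1}\operatorname{div}(\omega\times u). \tag{3.3}$$
The field $w(0)$ does not depend on the drift, and $\|w(0)\|_2=\varepsilon$.

The simplest drift is the global smooth solution of (1.1) on $\mathbb R^3$ with datum $w(0)$ and $f=0$. By uniqueness for (3.2), it coincides with $w$, so $Y=0$. We call it the *free vortex*. In general we assume only that
$$\int_0^T\|Y\|_\infty\,dt\le\ell^{5/4}. \tag{3.4}$$

**Proposition 3.2.** *Let $\ell$ be small and assume (3.4). Then the following hold on $[0,T]$.*

1. *$\|w\|_2\le C\varepsilon$, $\ \|\omega\|_1\le C\sqrt\ell$, and $\||x|\,w\|_\infty\le C\varepsilon/\ell$.*
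2. *For $|x|\ge C_1\sqrt\ell$, with $C_1$ absolute,*
$$|\omega|\le e^{-|x|/4\ell},\qquad|A|\le C\sqrt\ell\,|x|^{-1},\qquad|\nabla A|\le C\sqrt\ell\,|x|^{-2}.$$
3. *If $T=\ell^2$, then every field $u'$ with*
$$\sup_{t\le\ell^2}\|u'(t)-w(t)\|_{L^2(B_{\ell^{1/3}})}\le\eta\varepsilon$$
*carries an $(\varepsilon,\ell)$-vortex in $B_{\ell^{1/3}}$.*

**Proof.** Let $v=\tilde w$ and $\tilde\xi(x,s)=\ell^2U^{-1}\xi(\ell x,\ell s/U)$. Then $v=\mathcal B\tilde\xi$, $\tilde\xi(0)=\xi^0$, and
$$\partial_s\tilde\xi+(v+\tilde Y)\cdot\nabla\tilde\xi=\nu\Delta_5\tilde\xi,\qquad\int\|\tilde Y\|_\infty\,ds\le\ell^{1/4}.$$
Here $s\le1/\nu$, and we may assume $\nu\le1$.

*Step 1: uniform bounds.* The maximum principle gives $0\le\tilde\xi\le\|\xi^0\|_\infty$. Moreover,
$$\frac d{ds}\int\tilde\xi\,dx=-4\pi\nu\int\tilde\xi|_{r=0}\,dz\le0.$$
Consider the impulse $I=\int r^2\tilde\xi\,dx$. Since $r^2dx$ is a multiple of Lebesgue measure on $\mathbb R^5$, the viscous term does not change $I$. Nor does the self-induced velocity, because
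$$\int rv^r\tilde\xi\,dx=\int(v\times\operatorname{curl}v)\cdot e_z\,dx=0.$$
Hence
$$I'=2\int r\tilde Y^r\tilde\xi\,dx\le2\|\tilde Y\|_\infty\|\xi^0\|_1^{1/2}I^{1/2},$$
and so $I^{1/2}\le I(0)^{1/2}+C\ell^{1/4}$. Thus $N(\tilde\xi)\le\Lambda$ for an absolute constant $\Lambda$. By Lemma 2.1,
$$\|\operatorname{curl}v\|_1+\|v\|_{H^1}+\|v\|_\infty\le C. \tag{3.5}$$
In the original variables, $\|w\|_2\le C\varepsilon$, $\|w\|_\infty\le CU$ and $\|\omega\|_1\le CU\ell^2\le C\sqrt\ell$.

*Step 2: confinement.* Let $\langle x\rangle=(1+|x|^2)^{1/2}$. We have $\Delta_5e^{-\langle x\rangle}\le e^{-\langle x\rangle}$, so
$$C\exp\Big(\int_0^s(\|v+\tilde Y\|_\infty+\nu)\,ds'-\langle x\rangle\Big)$$
is a supersolution lying above $\tilde\xi$. The integral is at most $C/\nu\le C\ell^{-1/2}$. In the original variables,
$$|\omega(x,t)|\le C|x|\,\ell^{-7/2}\exp\big(C\ell^{-1/2}-|x|/\ell\big).$$
For small $\ell$, this is at most $e^{-|x|/4\ell}$ whenever $|x|\ge\frac12C_1\sqrt\ell$, provided $C_1$ is large.

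Let $|x|\ge C_1\sqrt\ell$ and $j\in\{1,2\}$. Splitting the integral at $|y|=|x|/2$,
$$\int|x-y|^{-j}|\omega(y)|\,dy\le C\|\omega\|_1|x|^{-j}+C\ell^{3-j}e^{-|x|/16\ell}\le C\sqrt\ell\,|x|^{-j}.$$
This proves 2. It also shows that $|x||w|\le C$ outside $B_{C_1\sqrt\ell}$. Inside that ball, $|x||w|\le C\sqrt\ell\,U=C\varepsilon/\ell$. This completes the proof of 1.

*Step 3: the energy survives.* The rescaled form of (3.3) is
$$\partial_sv=\nu\Delta v-\operatorname{curl}v\times(v+\tilde Y)-\nabla\tilde\pi. \tag{3.6}$$
Testing with $v$ and using (3.5) gives $\frac d{ds}\|v\|_2^2\ge-C\nu-C\|\tilde Y\|_\infty$. Thus
$$\|v(s)\|_2^2\ge1-C\nu s-C\ell^{1/4}.$$
Fix $\tau\in(0,\frac12)$ so that, for small $\ell$, the right-hand side is at least $\frac12$ for $s\le\tau/\nu$.

For each such $s$, Lemma 2.2 gives a ball $B$ of radius $L$ and a test pair for which the first two integrals in (3.1), computed for $v$, are at least $c_0$. The constants $c_0,L$ are absolute.

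In particular, $|v(s)|\ge c$ at some point of $B$, so $|w|\ge cU$ at some point of $\ell B$. By 2, $|w|\le C\ell^{-1/2}<cU$ outside $B_{C_1\sqrt\ell}$. Therefore $\ell B\subset B_{\ell^{1/3}}$ for small $\ell$.

*Step 4: the vortex moves.* Let $h\in(0,1)$, and let $\ell$ be so small that $\ell^{1/4}\le h\le\tau/\nu$. By (3.5) and (3.6), $\|\partial_sv\|_{H^{-1}}\le C(1+\|\tilde Y\|_\infty)$. For $s'\in[s,s+h]$, it follows that
$$\|v(s')-v(s)\|_2^2\le\|v(s')-v(s)\|_{H^{-1}}\|v(s')-v(s)\|_{H^1}\le Ch.$$
Testing (3.6) with the field $\varphi$ chosen at time $s$, we obtain
$$\int\big(v(s+h)-v(s)\big)\cdot\varphi\ge h\,(c_0-Ch^{1/2}-C\nu)-C\ell^{1/4}.$$
Fix an absolute $h$ with $Ch^{1/2}\le c_0/4$. For small $\ell$, the right-hand side is at least $c_0h/2$.

Put $\kappa=c_0h/4$. We have shown that $v$ satisfies (3.1) with $2\kappa$ in place of $\kappa$. A perturbation of size $\eta\le1$ in $L^2(B)$ changes each integral by at most $C\eta$. Choosing $\eta=\min\{1,\kappa/C\}$ proves 3. ∎

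### 3.2 Cutting off the vortex

Fix $\rho>0$ and a radial $\chi\in C_c^\infty(B_{4\rho};[0,1])$ which equals $1$ on $B_{3\rho}$. Let $S=\{3\rho\le|x|\le4\rho\}$, and define
$$W=\operatorname{curl}(\chi A)=\chi w+\nabla\chi\times A,\qquad g=\partial_tW-\Delta W+\operatorname{curl}W\times u+\nabla(\chi\pi).$$
The field $W$ is solenoidal and swirl-free. It is supported in $B_{4\rho}$ and equals $w$ in $B_{3\rho}$. Its initial value is smooth and does not depend on the drift. Below, $K$ denotes constants depending only on $\rho$.

**Lemma 3.3.** *Let $\ell$ be small and assume (3.4). Then $\|W(0)\|_2\le2\varepsilon$ and, on $[0,T]$,*
$$\|W-w\|_\infty+\|\operatorname{curl}W\|_{L^\infty(S)}\le K,\qquad\|g\|_2\le K(1+\|Y\|_\infty).$$

**Proof.** By Proposition 3.2, $\|\omega\|_1\le1$ and $|\omega|\le1$ outside $B_\rho$. Moreover, $|A|+|\nabla A|\le K\sqrt\ell$ outside $B_{2\rho}$. These bounds give all the claims except the one on $g$.

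By (3.3), $g$ vanishes outside $S$. On $S$, the product rule and (3.3) give
$$|g|\le K\Big(|\pi|+|(\partial_t-\Delta)A|+|\nabla w|+(|A|+|\nabla A|)(1+|u|)\Big),$$
where $|u|\le K+\|Y\|_\infty$.

To estimate $\nabla w$, split $\omega$ into its parts inside and outside $B_\rho$. The first is bounded in $L^1$ and supported away from $S$, while the second is bounded in $L^2$. The Calderón–Zygmund theorem gives $\|\nabla w\|_{L^2(S)}\le K$.

Finally, $\pi$ and $(\partial_t-\Delta)A=-(-\Delta)^{-1}\operatorname{curl}(\omega\times u)$ are combinations of first derivatives of the Newtonian potential of
$$\omega\times u=\omega\times Y+\operatorname{div}(w\otimes w)-\tfrac12\nabla|w|^2.$$
The first term contributes at most $K\|Y\|_\infty$ on $S$. The others contribute second-order Riesz transforms of products $w_iw_j$. These products are bounded in $L^1(B_{2\rho})$ and in $L^2(\mathbb R^3\setminus B_{2\rho})$, so the same splitting bounds their transforms in $L^2(S)$. ∎

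## 4 Applications to generic data

### 4.1 A criterion for saturation

**Lemma 4.1.** *Suppose that, for every $k\in\mathbb N$, a Leray–Hopf solution $u$ carries an $(\varepsilon_k,\ell_k)$-vortex in $G$, with $\varepsilon_k\le\frac12$ and $\ell_k\le\varepsilon_k^k$. Then $u$ is saturated in $G$.*

**Proof.** Fix $T>0$, take $k$ large and drop the index. We use that
$$\varepsilon_k^{\alpha}\ell_k^{-\beta}\to\infty\qquad\text{for all }\alpha\in\mathbb R\text{ and }\beta>0. \tag{4.1}$$

The first inequality in (3.1) implies $\|\tilde u(s)\|_{L^2(B)}\ge c$. After an integration by parts, it also bounds the $L^1(B)$ norm of $\tilde u\cdot\nabla\tilde u$ from below. The second inequality and the equation for $P$ do the same for the rescaled pressure. Hence, for almost every $t\le\tau\ell^2$,
$$\|u\|_{L^q(G)}\ge cU\ell^{3/q}\ \ (q\ge2),\qquad\|P\|_{L^q(G)}\ge cU^2\ell^{3/q},\qquad\|u\cdot\nabla u\|_{L^q(G)}\ge cU^2\ell^{3/q-1}.$$
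The norms of these three quantities in $L^p(0,T;L^q(G))$ are therefore at least
$$c\,\varepsilon\,\ell^{\frac2p+\frac3q-\frac32},\qquad c\,\varepsilon^2\ell^{\frac2p+\frac3q-3},\qquad c\,\varepsilon^2\ell^{\frac2p+\frac3q-4},$$
respectively. By (4.1), items 1–3 of Definition 1.3 follow. Item 1 is automatic for $q<2$.

Put $\delta=h\ell/U=h\ell^{5/2}/\varepsilon$. For $t\le\tau\ell^2$, the third inequality in (3.1) reads
$$\int\big(u(t+\delta)-u(t)\big)\cdot\varphi(x/\ell)\,dx\ge\kappa U\ell^3.$$
The test field has $H^1$ norm at most $C\ell^{1/2}$ and $L^2$ norm at most $C\ell^{3/2}$. Consequently,
$$\|\partial_tu\|_{L^p(0,T;H^1_\sigma(G)^*)}\ge\delta^{-1}\|u(\cdot+\delta)-u\|_{L^p(0,\tau\ell^2;H^1_\sigma(G)^*)}\ge c\,\varepsilon^2\ell^{\frac2p-\frac32}$$
and
$$\delta^{-\gamma}\|u(\cdot+\delta)-u\|_{L^2(0,\tau\ell^2;L^2(G))}\ge c\,\varepsilon^{1+\gamma}\ell^{1-\frac52\gamma}.$$
The last left-hand side is bounded as $k\to\infty$ if $u\in H^\gamma(0,T;L^2(G))$. Items 4 and 5 now follow from (4.1). ∎

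**Definition 4.2.** A datum, or a pair $(u^0,f)$, is *$k$-good in $G$* if each of its Leray–Hopf solutions carries an $(\varepsilon,\ell)$-vortex in $G$ for some $\varepsilon\le\frac12$ and $\ell\le\varepsilon^k$.

By Baire's theorem and Lemma 4.1, generic saturation in $G$ follows once we know that, for every $k$, *the interior of the set of $k$-good data is dense*. In the constructions below we always require $\ell\le\varepsilon^k$.

### 4.2 The proof of Theorem A

**Proof of Theorem A.** Let $a\in C^\infty_{c,\sigma}(\mathbb R^3)$ and $\varepsilon\in(0,\frac12]$. Let $\bar u$ be the strong solution with datum $a$. Take $\ell$ small, and such that $\bar u$ exists on $[0,\ell^2]$. Let $w$ be the free vortex, and put $w_y=w(\cdot-y)$.

The field $V_y=\bar u+w_y$ is a strong solution on $[0,\ell^2]$, whose force $F_y$ is the Leray projection of $\bar u\cdot\nabla w_y+w_y\cdot\nabla\bar u$. Both $\bar u$ and $w$ have compact orbits in $H^2$. Hence, as $|y|\to\infty$,
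$$\int_0^{\ell^2}\|F_y\|_2\,dt\to0,\qquad\sup_{t\le\ell^2}\|\bar u(t)\|_{L^2(B_1(y))}\to0,$$
while $\int_0^{\ell^2}\|V_y\|_\infty^2\,dt$ stays bounded.

Fix $y$ large. By Lemma 2.4, for all $u^0$ in a neighbourhood of $V_y(0)$, every Leray–Hopf solution satisfies
$$\sup_{t\le\ell^2}\|u(\cdot+y,t)-w(t)\|_{L^2(B_1)}\le\eta\varepsilon.$$
By Proposition 3.2, this whole neighbourhood is $k$-good in $\mathbb R^3$. Since $\|V_y(0)-a\|_2=\varepsilon$, and $a$ and $\varepsilon$ were arbitrary, the theorem follows. ∎

### 4.3 The proof of Theorem B

We first note that, if $0\in\Omega$, the fields in $C^\infty_{c,\sigma}(\Omega)$ which vanish near the origin are dense in $L^2_\sigma$. Indeed, near the origin we have $a=\operatorname{curl}\Theta$, where
$$\Theta(x)=\int_0^1s\,a(sx)\times x\,ds=O(|x|).$$
Subtracting $\operatorname{curl}(\chi_1(\cdot/\delta)\Theta)$, with $\chi_1$ a radial cut-off, changes $a$ by $O(\delta^{3/2})$ in $L^2$. This operation preserves swirl-free fields.

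**Proof of Theorem B.** Since $\Omega$ has a countable base, it suffices to treat one set $G$. We may assume that $0\in G$.

Let $f\in L^2(0,\infty;L^2_\sigma)$, and let $a\in C^\infty_{c,\sigma}(\Omega)$ vanish on $B_{5\rho}\subset G$. Let $W$ be the cut-off of the free vortex. Since $a$ and $W$ have disjoint supports, $V=a+W$ is a strong solution in $\Omega\times[0,\ell^2]$. Its force $F$ is the projection onto $L^2_\sigma(\Omega)$ of
$$a\cdot\nabla a-\Delta a+g+\operatorname{curl}W\times(W-w).$$
The last term is supported in $S$. By Lemma 3.3 with $Y=0$, the norm $\|F(t)\|_2$ is bounded independently of $\ell$.

Let $f_\ell$ be equal to $F$ on $(0,\ell^2)$ and to $f$ afterwards. Then $f_\ell\to f$ in $L^2(0,\infty;L^2_\sigma)$ as $\ell\to0$, and $\|V(0)-a\|_2\le2\varepsilon$. Moreover, $V=w$ in $B_{\ell^{1/3}}$ for small $\ell$. By Lemma 2.4 and Proposition 3.2, a neighbourhood of $(V(0),f_\ell)$ is $k$-good in $G$. Such pairs are dense, and the theorem follows. ∎

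**Remark 4.3.** Let $\Phi\ge0$ be continuous, with $\Phi(\lambda)/\lambda^{10/3}\to\infty$ as $\lambda\to\infty$. The first inequality in (3.1) gives $\int_{B\cap\{|\tilde u|\ge c\}}|\tilde u|^{10/3}\ge c$, so
$$\int_0^{\tau\ell^2}\!\!\int_G\Phi(|u|)\ge c\,\varepsilon^{10/3}\inf_{\lambda\ge cU}\frac{\Phi(\lambda)}{\lambda^{10/3}}.$$
In all our constructions, $\ell$ can be taken arbitrarily small once $\varepsilon$ is fixed. We may thus require in Definition 4.2 that the right-hand side exceed $k$. The residual sets in Theorems A–C can therefore be chosen so that $\int_0^T\!\int_G\Phi(|u|)=\infty$ for all $T>0$.

## 5 Unforced flows and the proof of Theorem C

Without a force, the cut-off error $g$ cannot be removed. It is also far too large for Lemma 2.4, whose constant grows exponentially in a power of $1/\ell$. Instead, we use the unknown solution itself as the drift in (3.2).

In this section, $\Omega=B_1$ or $\mathbb R^3$, and $f=0$. We fix a swirl-free field $a\in C^\infty_{c,\sigma}(B_1)$ vanishing on $B_{5\rho}\subset B_1$. The constants $K$ may now depend on $a$ and $\rho$, but not on $\varepsilon$ or $\ell$.

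Let $u$ be the strong solution in $\Omega$ with datum $a+W(0)$, extended by zero. On compact subintervals of $[0,T^*)$ it is Hölder continuous, by interpolation between $C_tH^2_x$ and $C^1_tL^2_x$. It is therefore a drift, and we define $\xi,w,Y,W,g$ accordingly.

**Proposition 5.1.** *There is $\varepsilon_0=\varepsilon_0(a,\rho)>0$ such that, for $\varepsilon\le\varepsilon_0$ and small $\ell$, we have $T^*>\ell^2$, the bound (3.4) holds with $T=\ell^2$, and*
$$\sup_{t\le\ell^2}\|u-w\|_{L^2(B_{\ell^{1/3}})}\le K\ell^{1/3}.$$

**Proof.** Put $Z=u-W$. Then $Z(0)=a$ and $Z\in C_t(H^2\cap H^1_\sigma)\cap C^1_tL^2_\sigma$. Let $\mathbb P$ be the Leray projection in $\Omega$, and let $\mathcal A=-\mathbb P\Delta$ be the Stokes operator. By (1.1) and the definition of $g$,
$$\partial_tZ+\mathcal AZ=-\mathbb P(\operatorname{curl}Z\times u+g).$$
Testing with $\mathcal AZ$, we find
$$D(t)\equiv\|\nabla Z(t)\|_2^2+\int_0^t\|\mathcal AZ\|_2^2\le\|\nabla a\|_2^2+\int_0^t\|\operatorname{curl}Z\times u+g\|_2^2. \tag{5.1}$$
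In both domains we have the standard estimates $\|\nabla^2Z\|_2\le C\|\mathcal AZ\|_2$ and $\|Z\|_\infty^2\le C\|\nabla Z\|_2\|\mathcal AZ\|_2$.

We use a continuity argument. Suppose that $T<T^*$, $T\le\ell^2$, and
$$\sup_{t\le T}D(t)\le\|\nabla a\|_2^2+1,\qquad\int_0^T\|Y\|_\infty\,dt\le\ell^{5/4}. \tag{5.2}$$
These bounds hold for small $T$. We show that both improve.

*Step 1: the external flow.* By Lemma 3.3, $\|Y\|_\infty\le\|Z\|_\infty+K$. The Cauchy–Schwarz inequality and (5.2) give
$$\int_0^T\|Y\|_\infty^2\,dt\le K\ell,\qquad\int_0^T\|Y\|_\infty\,dt\le K\ell^{3/2}\le\tfrac12\ell^{5/4}. \tag{5.3}$$

*Step 2: the external vorticity near the vortex.* In $B_{3\rho}$ we have $Z=u-w$. Write $\operatorname{curl}Z=\zeta x^\perp$ there. Since $u$ is a swirl-free solution of (1.1), the function $\operatorname{curl}u\cdot e_\theta/r$ solves the same linear equation as $\xi$. Hence so does $\zeta$. Moreover, $\zeta(0)=0$ in $B_{3\rho}$, and $|\zeta|\le|\nabla\operatorname{curl}Z|$.

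Let $\vartheta\in C_c^\infty(B_{3\rho})$ be radial and equal to $1$ on $B_{2\rho}$. Test the equation for $\zeta$ with $\vartheta^2\zeta$. The term $\frac2r\partial_r\zeta$ contributes
$$-2\pi\int\vartheta^2\zeta^2|_{r=0}\,dz-\int\frac{\partial_r(\vartheta^2)}r\,\zeta^2\,dx,$$
where $\partial_r(\vartheta^2)/r$ is bounded. Thus
$$\frac12\frac d{dt}\|\vartheta\zeta\|_2^2+\|\nabla(\vartheta\zeta)\|_2^2\le K\|\zeta\|_{L^2(B_{3\rho})}^2+K\|u\|_{L^3(B_{3\rho}\setminus B_{2\rho})}\|\vartheta\zeta\|_6\|\zeta\|_{L^2(B_{3\rho})}.$$
On $B_{3\rho}\setminus B_{2\rho}$ we have $u=w+Z$, with $|w|\le K$ and $\|Z\|_6\le K$. The $L^3$ norm above is therefore at most $K$. By the inequalities of Sobolev and Young,
$$\sup_{t\le T}\|\zeta(t)\|_{L^2(B_{2\rho})}^2\le K\int_0^T\|\nabla^2Z\|_2^2\,dt\le K. \tag{5.4}$$

*Step 3: closing the estimate.* Write $u=w+Y$. Inside $B_{2\rho}$ we have $|\operatorname{curl}Z\times w|\le|\zeta|\,|x||w|$, and outside it $|w|\le K$. By Proposition 3.2 and (5.4),
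$$\|\operatorname{curl}Z\times u\|_2\le\|\zeta\|_{L^2(B_{2\rho})}\||x|\,w\|_\infty+K(1+\|Y\|_\infty)\|\nabla Z\|_2\le K\frac\varepsilon\ell+K(1+\|Y\|_\infty).$$
Insert this and Lemma 3.3 into (5.1), and use (5.3) and $T\le\ell^2$. We obtain
$$D(t)\le\|\nabla a\|_2^2+K\varepsilon^2+K\ell.$$
For $\varepsilon\le\varepsilon_0$ and small $\ell$, this is at most $\|\nabla a\|_2^2+\frac12$.

By continuity, (5.2) holds for every $T<T^*$ with $T\le\ell^2$. For fixed $\ell$, the norm $\|\nabla W\|_2=\|\operatorname{curl}W\|_2$ is bounded by (3.5) and Lemma 3.3. Thus $\|\nabla u\|_2$ stays bounded, and $T^*>\ell^2$ by Theorem 2.3. Finally,
$$\|u-w\|_{L^2(B_{\ell^{1/3}})}=\|Z\|_{L^2(B_{\ell^{1/3}})}\le C\ell^{1/3}\|Z\|_6\le K\ell^{1/3}.\qquad ∎$$

**Proof of Theorem C.** Fix a neighbourhood $G$ of the origin, from a countable base. For small $\ell$, we have $B_{\ell^{1/3}}\subset G$ and $K\ell^{1/3}\le\eta\varepsilon/2$. By Proposition 5.1, Lemma 2.4 and Proposition 3.2, a neighbourhood of $a+W(0)\in\mathcal X$ is $k$-good in $G$. The fields $a$ considered above are dense in $\mathcal X$, by Section 4.3, and $\|W(0)\|_2\le2\varepsilon$. This proves the first assertion.

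Now let $\Omega=\mathbb R^3$. For each swirl-free $b\in C^\infty_{c,\sigma}(B_1)$, let $u^b$ be its global smooth solution. Let $\mathcal U_k\subset\mathcal X$ be the union over all such $b$ of the open balls with centre $b$ and radius
$$k^{-1}\exp\Big(-\frac14\int_0^k\|u^b\|_\infty^2\,dt\Big).$$
This set is open and dense.

If $u^0\in\bigcap_k\mathcal U_k$, Lemma 2.4 gives fields $b_k$ such that every Leray–Hopf solution satisfies $\sup_{t\le k}\|u-u^{b_k}\|_2\le1/k$. Hence $u$ is unique, swirl-free and continuous into $L^2$. Passing to the limit in the energy equality for $u^{b_k}$, we see that $u$ satisfies the energy inequality starting from any time $s$.

For almost every $s>0$, we have $u(s)\in H^1$. The local solution with datum $u(s)$ is swirl-free and belongs to $H^2$ at positive times [RRS], so it is global and smooth by Theorem 2.3. By weak–strong uniqueness [Se], it coincides with $u$ on $[s,\infty)$. Thus $u$ is smooth for $t>0$ and satisfies the energy equality on each interval $[s,t]$ with $s>0$. Continuity into $L^2$ allows us to let $s\to0$. ∎

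Corollary D follows from Theorems A–C by taking any $\gamma\in(\frac25,\frac12)$.

## 6 Concluding discussion

The open mapping principle of [GKL] reduces solvability for generic data to an a priori estimate. For (1.1), the estimates which remained undecided would have required the nonlinearity to accelerate dissipation for *all* data of large Reynolds number. Proposition 3.2 shows that it does not. For time regularity, the nonlinearity is in fact harmful: the Stokes exponents $2$ and $1/2$ drop to $4/3$ and $2/5$.

Our results have some limitations. The loss of regularity takes place in the initial layer and, as Theorem C shows, it occurs for solutions which are smooth at all positive times. It says nothing about blow-up. We also use (1.2), through Lemma 2.4, so weak solutions which violate the energy inequality are not covered.

Two questions remain open. The first concerns the range $q>6$. Leray–Hopf solutions on $\mathbb R^3$ belong to $L^1_tL^\infty_x$, by the estimates of [FGT], see also [RRS]. Theorem A excludes $L^p_tL^\infty_x$ only for $p>4/3$. Closing this gap seems to require flows which concentrate their velocity, whereas ours only preserve it.

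The second concerns unforced flows on $\mathbb T^3$, and unforced flows without symmetry in bounded domains. There the surroundings of the vortex are not axisymmetric, and three-dimensional instabilities may destroy it well before the viscous time. We do not know whether (1.3) is optimal in those settings.

## References

[CCFS] A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy. Energy conservation and Onsager's conjecture for the Euler equations. *Nonlinearity* 21 (2008).

[CJ] K. Choi, I.-J. Jeong. On vortex stretching for anti-parallel axisymmetric flows. Preprint (2021).

[FS] H. Feng, V. Šverák. On the Cauchy problem for axi-symmetric vortex rings. *Arch. Ration. Mech. Anal.* 215 (2015).

[FGT] C. Foias, C. Guillopé, R. Temam. New a priori estimates for Navier–Stokes equations in dimension 3. *Comm. Partial Differential Equations* 6 (1981).

[Fr] A. Friedman. *Partial Differential Equations of Parabolic Type*. Prentice-Hall, 1964.

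[Ga] L. Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100.

[GS] Th. Gallay, V. Šverák. Remarks on the Cauchy problem for the axisymmetric Navier–Stokes equations. *Confluentes Math.* 7 (2015).

[GKL] A. Guerra, L. Koch, S. Lindberg. Nonlinear open mapping principles, with applications to the Jacobian equation and other scale-invariant PDEs. arXiv:2010.10497.

[Ho] E. Hopf. Über die Anfangswertaufgabe für die hydrodynamischen Grundgleichungen. *Math. Nachr.* 4 (1951).

[JX] Q. Jiu, Z. Xin. Smooth approximations and exact solutions of the 3D steady axisymmetric Euler equations. *Comm. Math. Phys.* 287 (2009).

[La] O. A. Ladyzhenskaya. Unique global solvability of the three-dimensional Cauchy problem for the Navier–Stokes equations in the presence of axial symmetry. *Zap. Nauchn. Sem. LOMI* 7 (1968).

[LMNP] S. Leonardi, J. Málek, J. Nečas, M. Pokorný. On axially symmetric flows in $\mathbb R^3$. *Z. Anal. Anwendungen* 18 (1999).

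[Le] J. Leray. Sur le mouvement d'un liquide visqueux emplissant l'espace. *Acta Math.* 63 (1934).

[Li] S. Lindberg. On the integrability properties of Leray–Hopf solutions of the Navier–Stokes equations on $\mathbb R^3$. Preprint (2024).

[JLL] J.-L. Lions. *Quelques méthodes de résolution des problèmes aux limites non linéaires*. Dunod, 1969.

[PLL] P.-L. Lions. *Mathematical Topics in Fluid Mechanics, Vol. 1*. Oxford University Press, 1996.

[RRS] J. C. Robinson, J. L. Rodrigo, W. Sadowski. *The Three-Dimensional Navier–Stokes Equations*. Cambridge University Press, 2016.

[Se] J. Serrin. The initial value problem for the Navier–Stokes equations. In *Nonlinear Problems*, University of Wisconsin Press, 1963.

[Sh] M. Shinbrot. Fractional derivatives of solutions of the Navier–Stokes equations. *Arch. Ration. Mech. Anal.* 40 (1971).

[So] H. Sohr. *The Navier–Stokes Equations: An Elementary Functional Analytic Approach*. Birkhäuser, 2001.

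[UY] M. R. Ukhovskii, V. I. Yudovich. Axially symmetric flows of ideal and viscous fluids filling the whole space. *J. Appl. Math. Mech.* 32 (1968).

[Zh] K. Zhang. On Shinbrot's conjecture for the Navier–Stokes equations. *Proc. Roy. Soc. London Ser. A* 440 (1993).
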